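\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rema}{Remark}

\begin{document}

\title[The metric coarea formula in Carnot groups]{The critical dimension for the metric coarea formula in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
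We determine the dimensions $t$ for which the coarea formula holds for all Lipschitz maps from a noncommutative Carnot group to metric spaces of $\sigma$-finite $\cH^t$ measure. It holds exactly when $t$ is at most the topological dimension of the smallest Heisenberg quotient of the group. For every larger real $t$, up to the metric dimension $Q$, we construct a Lipschitz map onto a locally Ahlfors $t$-regular space whose level sets are all locally Ahlfors $(Q-t)$-regular. The first Heisenberg group admits such maps exactly for $t\in\{1,2\}\cup(3,4]$.
\end{abstract}

\maketitle

\section{Introduction}

The coarea formula recovers the integral of a Jacobian from the measures of the level sets of a Lipschitz map. Its extension to Carnot groups is one of the basic problems of sub-Riemannian geometric measure theory, and it has been studied mainly for maps into another Carnot group. In that setting Magnani \cite{M02} proved that the integral of the measures of the level sets is at most the integral of the coarea factor. Equality was obtained for real-valued maps \cite{M05}, for maps from the Heisenberg group $\H^n$ to $\R^k$ with $k\le n$ \cite{M11}, under a splitting condition \cite{JNV}, and for more regular maps \cite{KV,Ko,MST}. Antonelli and Young \cite{AY} recently proved it for Lipschitz maps from $\H^n$ to $\R^{2n}$. Corni \cite{Co} showed that Magnani's inequality can be reversed, up to a constant, for continuously Pansu differentiable submersions with uniformly lower Ahlfors regular level sets.

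When the domain is Euclidean, the target needs no structure. Karmanova \cite{Ka} and Reichel \cite{Re} proved the coarea formula for Lipschitz maps into any metric space of $\sigma$-finite $\cH^k$ measure; see also \cite{EGH}. Their theorem rests on Kirchheim's metric differentiability theorem \cite{Ki}, which is false in Carnot groups \cite{KM,LLR}. Only differentiability in the horizontal directions survives \cite{Pl}. In this paper we find exactly how much of the metric coarea formula survives with it.

For a noncommutative Carnot group $\G$, let $h(\G)$ be the least topological dimension of a Heisenberg group that is a quotient of $\G$ (Definition \ref{def:h}). Thus $h(\G)\geq3$ and $h(\H^n)=2n+1$.

\begin{theo}\label{main1}
Let $\G$ be a noncommutative Carnot group of metric dimension $Q$, endowed with a homogeneous distance, and let $0<t\le Q$. The formula
\begin{equation}\label{coarea}
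\int_A C_t(\md f(x))\,d\cS^Q(x)=\int_X\cS^{Q-t}(f^{-1}(y))\,d\cH^t(y)
\end{equation}
holds for every metric space $X$ of $\sigma$-finite $\cH^t$ measure, every measurable $A\subset\G$ and every Lipschitz map $f:A\to X$ if and only if $t\le h(\G)$. The inequality $\le$ holds for every $t$.
\end{theo}

Here $\cS^\alpha$ is the spherical Hausdorff measure, the seminorm $\md f(x)$ is the horizontal metric differential (Definition \ref{def:md}), and $C_t$ is its coarea factor (Definition \ref{def:factor}). This factor is nonzero exactly when the rank of the seminorm is $t$. The last assertion is a reverse coarea inequality with constant one and with no hypothesis on the level sets. For metric targets, it is the analogue of Magnani's inequality that can fail.

At some integers the failure has a simple cause. If $t$ is the metric dimension of a noncommutative quotient of $\G$, the projection violates \eqref{coarea} because $\md f$ ignores the higher layers. One might expect such projections to account for every failure, so that only integer dimensions could carry a nonzero coarea integral. This is not the case. Call a Lipschitz surjection $f:\G\to X$ a \emph{$t$-regular fibration} if, at small scales, $X$ and the images of balls have the size of $t$-dimensional balls and all level sets are uniformly Ahlfors $(Q-t)$-regular (Definition \ref{def:fib}). The level sets then have the regularity assumed in \cite{Co}. Let $V_1$ be the first layer of $\G$.

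\begin{theo}\label{main2}
Let $\G$ and $t$ be as in Theorem \ref{main1}. Then $\G$ admits a $t$-regular fibration if and only if
$$t\in\{1,\dots,\dim V_1\}\cup(h(\G),Q].$$
If $t>h(\G)$, the fibration can be chosen with $\rank\md f<t$ almost everywhere.
\end{theo}

For $\H^1$ the admissible set is $\{1,2\}\cup(3,4]$. For these fibrations with $t>h(\G)$, the left-hand side of \eqref{coarea} is zero and the right-hand side is comparable to $\cS^Q(A)$. When $t$ is not an integer, no quotient of $\G$ has dimension $t$, so a differential with values in a quotient group would not repair the formula. We do not address here the formula with the Pansu differential for noncommutative Carnot targets.

The positive part of Theorem \ref{main1} rests on a dimension gap (Theorem \ref{gap}): at almost every point that contributes to the right-hand side of \eqref{coarea}, the rank of $\md f$ either equals $t$ or lies in $[h(\G)-1,t-1)$. Where the rank equals $t$, we factor the map through $\R^t$, as in the metric implicit function theorem of \cite{EGH}. This step needs the coarea formula for Euclidean targets, which we prove in Proposition \ref{euclid}. That proof uses an idea of Antonelli and Young: a square function estimate, in their case that of \cite{FO}, controls the change in the measure of a level set from one scale to the next.

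The fibrations are obtained by identifying points along the commutator subgroup at every scale. Identifications at all scales go back to Laakso \cite{La}; see also \cite{KS}. Le Donne, Li and Rajala \cite{LLR} introduced shortcuts along the center of $\H^1$, in a construction that preserves the dimension. Regular fibrations are a variant of the regular mappings between dimensions of David and Semmes \cite{DS}; see also \cite{BTW}.

As applications we obtain a Sard-type theorem (Corollary \ref{sard}) and the coarea formula in every dimension for targets with the Radon--Nikod\'ym property (Corollary \ref{rnp}).

\section{Preliminary definitions and results}

The notation $a\lesssim b$ stands for $a\le Cb$, with $C$ independent of the points and scales under consideration, and $a\approx b$ stands for $a\lesssim b\lesssim a$.

Throughout the paper $\G$ is a Carnot group of step $s\ge2$, with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$, unit element $o$, dilations $\delta_r$ and metric dimension $Q=\sum_i i\dim V_i$. It carries a homogeneous distance $d$, that is, a left invariant distance which is $1$-homogeneous under dilations. We put $\|x\|=d(o,x)$, and balls $B(x,r)$ are closed. An \emph{h-homomorphism} is a group homomorphism that commutes with dilations.

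The spherical measure $\cS^\alpha$ is built from the gauge $B(x,r)\mapsto r^\alpha$, so $\cS^0$ is the counting measure. We write $\mu=\cS^Q$; this is a bi-invariant Haar measure. If $\K$ is a homogeneous subgroup of metric dimension $\alpha$, then $\cS^\alpha$ restricts to a Haar measure of $\K$ and, by \cite[Proposition 3.1]{Co},
\begin{equation}\label{flat}
\cS^\alpha(\K\cap B(z,r))\le r^\alpha\qquad\text{for all }z\in\G,\ r>0 .
\end{equation}
The Hausdorff measures $\cH^t$ are normalized so that $\cH^k=\cL^k$ on $\R^k$. If $E$ is a Borel subset of a metric space and $\cH^t(E)<\infty$, the upper density $\limsup_{r\to0}r^{-t}\cH^t(E\cap B(y,r))$ is finite at $\cH^t$-a.e. $y\in E$ and zero at $\cH^t$-a.e. $y\notin E$ \cite[2.10.19]{Fe}.

\begin{theo}[{\cite[2.10.25]{Fe}, \cite{EH}}]\label{eil}
If $g:Y\to Y'$ is a Lipschitz map between metric spaces and $0\le t\le t'$, then for every $E\subset Y$
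$$\int^*_{Y'}\cH^{t'-t}(E\cap g^{-1}(y))\,d\cH^t(y)\le C(t,t')\,\mathrm{Lip}(g)^t\,\cH^{t'}(E).$$
\end{theo}

A Lipschitz map $u:\G\to\R^k$ is Pansu differentiable at a.e. $x$ \cite{Pa}: the maps $(u(x\delta_r\,\cdot)-u(x))/r$ converge locally uniformly, as $r\to0$, to an h-homomorphism $Du(x)$. This homomorphism factors through $V_1$. By the Whitney extension theorem \cite[Theorem 5.2]{FSSC}, almost all of $\G$ is covered by countably many compact sets on each of which $u$ and $Du$ agree with a continuously Pansu differentiable map and its differential.

Let $f:A\to X$ be Lipschitz, with $A\subset\G$ measurable. Since $f(A)$ is separable, we embed it isometrically in $\ell^\infty$ and extend $f$ to a Lipschitz map $(f_1,f_2,\dots):\G\to\ell^\infty$, still denoted by $f$.

\begin{defi}\label{def:md}
The \emph{horizontal metric differential} of $f$ is the seminorm on $V_1$ defined for a.e. $x$ by $\md f(x)(v)=\sup_n|Df_n(x)(\exp v)|$. The \emph{rank} of a seminorm $N$ on $V_1$ is the codimension of $\ker N$.
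\end{defi}

For fixed $v$ and a.e. $x$, the number $\md f(x)(v)$ is the metric speed of the curve $\tau\mapsto f(x\exp\tau v)$ at $\tau=0$; see \cite{Ki,Pl}. Hence, almost everywhere on $A$, it depends neither on the embedding nor on the extension.

\begin{defi}[Coarea factor]\label{def:factor}
Let $N$ be a seminorm on $V_1$ and let $L_N$ be the natural h-homomorphism from $\G$ onto the normed space $(V_1/\ker N,N)$. If $\rank N=t$, then $C_t(N)$ is the positive constant such that, for all Borel sets $E$,
$$C_t(N)\,\mu(E)=\int\cS^{Q-t}(E\cap L_N^{-1}(\xi))\,d\cH^t(\xi).$$
Otherwise $C_t(N)=0$. For an h-homomorphism $L:\G\to\R^k$, we denote by $C_k(L)$ the factor of the seminorm $v\mapsto|L(\exp v)|$.
\end{defi}

The constant exists by uniqueness of Haar measure.

\begin{theo}[{\cite[Theorem 2.6]{M02}}]\label{mag}
If $u:\G\to\R^k$ is Lipschitz, $k\le Q$, and $E$ is measurable, then
$$\int_{\R^k}\cS^{Q-k}(E\cap u^{-1}(a))\,da\le\int_EC_k(Du)\,d\mu .$$
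\end{theo}

\begin{defi}
The \emph{coarea measure} of $f$ in dimension $t$ is
$$\sigma_f(E)=\int\cS^{Q-t}(E\cap f^{-1}(y))\,d\cH^t(y).$$
\end{defi}

\begin{rema}\label{borel}
For compact $E$, the function $(y,x,r)\mapsto\cS^{\alpha}(E\cap f^{-1}(y)\cap B(x,r))$ is Borel. Indeed, it is the limit of the approximating premeasures computed with open balls, and these are upper semicontinuous in $(y,x,r)$. Together with Theorem \ref{eil}, this shows that $\sigma_f$ is a measure on the $\mu$-measurable sets and that $\sigma_f\lesssim\mu$. The right-hand side of \eqref{coarea} is $\sigma_f(A)$.
\end{rema}

\begin{defi}\label{def:h}
Let $2n$ be the least rank of the alternating forms $\omega([\cdot,\cdot])$ on $V_1$, where $\omega$ ranges over the nonzero linear forms on $V_2$. We set $h(\G)=2n+1$.
\end{defi}

Equivalently, $n$ is the least integer for which there is a surjective h-homomorphism $\G\to\H^n$.

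\begin{defi}\label{def:fib}
A Lipschitz surjection $f:\G\to X$ is a \emph{$t$-regular fibration} if there is $\bar r>0$ such that for all $x\in\G$ and $0<r<\bar r$
\begin{gather}
\cH^t(f(B(x,r)))\gtrsim r^t,\qquad \cH^t(B(f(x),r))\lesssim r^t,\label{R1}\\
\cS^{Q-t}\big(f^{-1}(f(x))\cap B(x,r)\big)\approx r^{Q-t}.\label{R2}
\end{gather}
\end{defi}

This notion does not depend on the homogeneous distance. A $t$-regular fibration satisfies $\sigma_f(B(x,2r))\gtrsim r^Q$ for small $r$, hence $\sigma_f\approx\mu$.

\section{Coarea formula}

We begin with Euclidean targets.

\begin{prop}\label{euclid}
Let $u:\G\to\R^k$ be Lipschitz and let $E$ be a measurable set on which $Du$ is surjective.
\begin{itemize}
\item[(i)] We have $\int_EC_k(Du)\,d\mu=\int_{\R^k}\cS^{Q-k}(E\cap u^{-1}(a))\,da$. In particular $\mu(E\cap u^{-1}(S))=0$ whenever $\cL^k(S)=0$.
\item[(ii)] For a.e. $x\in E$ there is $c>0$ such that, as $r\to0$,
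$$\cL^k\big(B(u(x),cr)\setminus u(E\cap B(x,r))\big)=o(r^k).$$
\end{itemize}
\end{prop}

\begin{proof}
Put $\alpha=Q-k$. We may split $E$ into countably many pieces and a null set. So we assume that $u$ is continuously Pansu differentiable with compact support, that $E$ is a compact subset of a bounded open set $\Omega$, and that $J=\det(X_1u,\dots,X_ku)$ is positive on $\overline\Omega$ for some basis $(X_i)$ of $V_1$.

Let $\Delta=\sum_iX_i^2$ and $u_\tau=e^{\tau^2\Delta}u$. The maps $(u(x\delta_\tau\,\cdot)-u(x))/\tau$ are uniformly Lipschitz and converge to $Du(x)$, uniformly in $x$. The operator $e^{\Delta}$ is convolution with a symmetric Schwartz function of integral one \cite[Chapter 1]{FS}, so it fixes $Du(x)$. Therefore
\begin{equation}\label{smooth}
\frac{u_\tau(x\delta_\tau\,\cdot)-u(x)}{\tau}\longrightarrow Du(x)\quad\text{in }C^\infty_{\rm loc}(\G)\text{ as }\tau\to0,\text{ uniformly in }x.
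\end{equation}
In particular $u_\tau\to u$, $X_iu_\tau\to X_iu$ and $\partial_\tau u_\tau=2\tau\Delta u_\tau\to0$ uniformly. The subelliptic estimate $\|X_iX_jv\|_2\lesssim\|\Delta v\|_2$ of \cite{Fo} and the spectral theorem give
\begin{equation}\label{square}
\int_0^\infty\!\!\int_\G|\partial_\tau u_\tau|\,|X_iX_ju_\tau|\,d\mu\,d\tau\lesssim\int_0^\infty\tau\|\Delta u_\tau\|_2^2\,d\tau\lesssim\sum_l\|X_lu\|_2^2<\infty .
\end{equation}
Fix $\tau_0$ such that $J_\tau=\det(X_1u_\tau,\dots,X_ku_\tau)\approx1$ on $\Omega$ for $\tau<\tau_0$. Then $u_\tau$ is a smooth submersion on $\Omega$. So there are measures $\nu_{a,\tau}$ on $\Omega\cap u_\tau^{-1}(a)$, depending smoothly on $(a,\tau)$, with $J_\tau\mu=\int\nu_{a,\tau}\,da$ on $\Omega$.

\medskip
\textbf{Claim 1.} There are smooth functions $b_1,\dots,b_k,e$ on $\Omega\times(0,\tau_0)$ such that $b_i\to0$ uniformly as $\tau\to0$, $e$ is integrable, and
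\begin{equation}\label{transport}
\frac{d}{d\tau}\int\varphi\,d\nu_{a,\tau}=\int\Big(\partial_\tau\varphi+\sum_ib_iX_i\varphi+e\varphi\Big)d\nu_{a,\tau}
\end{equation}
for every $a$ and every smooth $\varphi(x,\tau)$ with compact support in $x\in\Omega$.

Let $g\in C_c^\infty(\R^k)$. The pullback of $g\,da_1\wedge\dots\wedge da_k$ under $(x,\tau)\mapsto u_\tau(x)$ is closed. Evaluating its exterior derivative on $(\partial_\tau,X_1,\dots,X_k)$, we get
$$\partial_\tau\big(g(u_\tau)J_\tau\big)+\sum_{i=1}^kX_i\big(b_i\,g(u_\tau)J_\tau\big)=e\,g(u_\tau)J_\tau .$$
Here $b_iJ_\tau$ is, up to sign, the determinant with columns $\partial_\tau u_\tau$ and $X_lu_\tau$, $l\ne i$. The function $eJ_\tau$ is a signed sum over $i<j$ of the determinants with columns $[X_i,X_j]u_\tau$, $\partial_\tau u_\tau$ and $X_lu_\tau$, $l\ne i,j$. Thus $|b_i|\lesssim|\partial_\tau u_\tau|$, and $e$ is integrable by \eqref{square}. Multiply by $\varphi$ and integrate by parts. Since $g$ is arbitrary, \eqref{transport} follows.

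\medskip
For a.e. $a$ we have $\int_0^{\tau_0}\int(1+|e|)\,d\nu_{a,\tau}\,d\tau<\infty$. For such $a$, the measure $W_a=|e|\,d\nu_{a,\tau}\,d\tau$ is finite on $\Omega\times(0,\tau_0)$. By \eqref{transport}, as $\tau\to0$ the measures $\nu_{a,\tau}$ converge weakly in $\Omega$ to a Radon measure $\nu_a$ carried by $u^{-1}(a)$. For each test function the convergence also holds in $L^1(da)$, so
\begin{equation}\label{disint}
J\mu=\int\nu_a\,da\quad\text{on }\Omega .
\end{equation}

\textbf{Claim 2.} Put $\Theta=J/C_k(Du)$. For $a$ as above and $\nu_a$-a.e. $x$,
$$\limsup_{r\to0}\ \sup_{z\in B(x,r)}r^{-\alpha}\nu_a(B(z,r))\le\Theta(x).$$

Let $u(x)=a$, $z\in B(x,r)$ and $0<\eta<1/3$. Take a smooth function with values in $[0,1]$, equal to $1$ on $B(z,(1+\eta)r)$ and supported in $B(z,(1+2\eta)r)$. Let $\varphi$ solve $\partial_\tau\varphi+\sum b_iX_i\varphi=0$ for $\tau\le r$, with this function as datum at $\tau=r$. The characteristics are horizontal curves of length $o(r)$. So, for small $r$, each $\varphi(\cdot,\tau)$ equals $1$ on $B(z,(1+\eta/2)r)$ and vanishes outside $B(x,3r)$. By \eqref{transport},
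$$\nu_a(B(z,r))\le\nu_{a,r}\big(B(z,(1+2\eta)r)\big)+W_a\big(B(x,3r)\times(0,r)\big).$$
By \eqref{smooth}, the image of $r^{-\alpha}\nu_{a,r}$ under $y\mapsto\delta_{1/r}(x^{-1}y)$ converges weakly to $\Theta(x)$ times the restriction of $\cS^\alpha$ to $\ker Du(x)$. Using \eqref{flat} and letting $\eta\to0$, we obtain, uniformly in $z$,
\begin{equation}\label{almost}
\nu_a(B(z,r))\le(\Theta(x)+o(1))\,r^\alpha+W_a\big(B(x,3r)\times(0,r)\big).
\end{equation}
Given $\eta>0$, consider the points $x$ at which the last term exceeds $\eta\,\nu_a(B(x,15r))$ for arbitrarily small $r$. By the $5r$-covering lemma, they form a set of $\nu_a$-measure at most $\eta^{-1}W_a(\Omega\times(0,\tau))$ for every $\tau>0$, hence a null set. So at $\nu_a$-a.e. $x$ the last term is $o(\nu_a(B(x,15r)))$. At such a point $m(r)=r^{-\alpha}\nu_a(B(x,r))$ satisfies $m(r)\le\Theta(x)+1+\frac12m(15r)$ for small $r$, so $m$ stays bounded as $r\to0$. The last term of \eqref{almost} is then $o(r^\alpha)$, which proves the claim.

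\medskip
Claim 2 and the definition of $\cS^\alpha$ give $\int_E\Theta^{-1}d\nu_a\le\cS^\alpha(E\cap u^{-1}(a))$; see \cite[2.10.17]{Fe}. Integrating in $a$ and using \eqref{disint}, we get the inequality $\le$ in (i). The opposite one is Theorem \ref{mag}.

To prove (ii), apply the Lebesgue differentiation theorem to the functions $\int_0^{1/n}|e|\,d\tau$. It shows that a.e. $x\in E$ is a density point of $E$ with $\int_0^r\int_{B(x,r)}|e|\,d\mu\,d\tau=o(r^Q)$. Let $\varphi\ge0$ be smooth, supported in $B(o,1)$ and equal to $1$ near $o$, and put $\varphi_r(y)=\varphi(\delta_{1/r}(x^{-1}y))$. By \eqref{transport} and \eqref{disint},
$$\int_{\R^k}\Big|\int_E\varphi_r\,d\nu_a-\int\varphi_r\,d\nu_{a,r}\Big|\,da=o(r^Q).$$
By \eqref{smooth} there is $c>0$ such that $\int\varphi_r\,d\nu_{a,r}\ge cr^\alpha$ when $|a-u(x)|\le cr$ and $r$ is small. Hence $\nu_a(E\cap B(x,r))>0$ for all these $a$, outside a set of measure $o(r^k)$.
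\end{proof}

In the next three statements we rescale the target so that $f$ is $1$-Lipschitz.

\begin{prop}\label{fullrank}
Let $t=k$ be an integer, let $X$ have $\sigma$-finite $\cH^k$ measure, and let $f:A\to X$ be Lipschitz with $\rank\md f=k$ on $A$. Then $\sigma_f(A)=\int_AC_k(\md f)\,d\mu$.
\end{prop}

\begin{proof}
Both sides are absolutely continuous measures, so we may repeatedly split $A$ into countably many compact pieces $E$ and a null set. The forms $Df_n(x)$ span a space of dimension $k$. Hence we may assume that $\cH^k(f(E))<\infty$ and that $u=g\circ f$ has surjective differential on $E$, where $g:\ell^\infty\to\R^k$ selects $k$ coordinates. By Theorem \ref{eil}, the set $f(E)\cap g^{-1}(a)$ is finite for a.e. $a$. By Proposition \ref{euclid}(i) we may assume that it is finite for every $a$. The Lusin--Novikov theorem \cite[18.10]{Ke} splits $f(E)$ into countably many Borel sets on which $g$ is injective, so we assume that $g$ is injective on $f(E)$.

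By Proposition \ref{euclid}(ii), almost all of $E$ is covered by countably many compact sets $E'\subset E$ with the following property. For some $c>0$, all $x\in E'$ and all $r\le\diam E'$, the set $u(E\cap B(x,r))$ fills at least three quarters of $B(u(x),cr)$. Let $x,x'\in E'$ and suppose that $r=\|f(x)-f(x')\|_\infty/3$ is positive. The sets $f(E\cap B(x,r))$ and $f(E\cap B(x',r))$ are disjoint, and so are their images under $g$. This forces $|u(x)-u(x')|\gtrsim cr$. Therefore $f=\phi\circ u$ on $E'$, where $\phi:u(E')\to\ell^\infty$ is bi-Lipschitz.

Extend $\phi$ to a Lipschitz map on $\R^k$. For a.e. $a\in u(E')$, its metric differential $\md\phi(a)=\sup_n|D\phi_n(a)\,\cdot\,|$ is a norm. Write the $k$-dimensional Hausdorff measure of this norm as $j(a)\cL^k$. Kirchheim's area formula \cite{Ki} states that $\phi$ carries the measure $j\cL^k$ on $u(E')$ to $\cH^k$ on $f(E')$. By Proposition \ref{euclid}(i), for measurable $F\subset E'$,
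$$\sigma_f(F)=\int\cS^{Q-k}(F\cap u^{-1}(a))\,j(a)\,da=\int_Fj(u)\,C_k(Du)\,d\mu .$$
The same proposition shows that all $\phi_n$ are differentiable at $u(x)$ for a.e. $x\in E'$. Hence $\md f=\md\phi(u)\circ Du$ a.e. on $E'$, and the last integrand is $C_k(\md f)$.
\end{proof}

A \emph{blow-up} of $f$ at $x_0$ is a pseudodistance $\rho$ on $\G$ which is a locally uniform limit of
$$\rho_j(x,y)=r_j^{-1}\|f(x_0\delta_{r_j}x)-f(x_0\delta_{r_j}y)\|_\infty,\qquad r_j\to0 .$$
Blow-ups exist by the Arzel\`a--Ascoli theorem, and they satisfy $\rho\le d$. Wherever the coarea measure is present, they are regular in the sense of David and Semmes.

\begin{prop}\label{blowup}
Let $0<t\le Q$. For $\sigma_f$-a.e. $x_0$, every blow-up $\rho$ at $x_0$ has the following properties, where $N=\md f(x_0)$.
\begin{itemize}
\item[(a)] $L_N$ is $1$-Lipschitz with respect to $\rho$, and $\rho(x,x\exp v)=0$ for all $x\in\G$, $v\in\ker N$.
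\item[(b)] Every bounded subset of $\G$ has finite $\cH^t$ measure with respect to $\rho$.
\item[(c)] $\mu(\{y\in B(x,R):\rho(x,y)\le r\})\lesssim R^{Q-t}r^t$ for all $x\in\G$ and $r,R>0$.
\end{itemize}
\end{prop}

\begin{proof}
Property (a) holds at every Lebesgue point $x_0$ of $\md f$ at which all $f_n$ are differentiable. Its first part follows from $\rho(x,y)\ge|Df_n(x_0)(x^{-1}y)|$. For the second part, if $v\in\ker N$ and $B$ is a ball, then
$$\int_B\rho_j(x,x\exp v)\,d\mu(x)\le\int_0^1\!\!\int_B\md f\big(x_0\delta_{r_j}(x\exp\tau v)\big)(v)\,d\mu(x)\,d\tau\longrightarrow0 .$$

Put $\alpha=Q-t$. We show that every set of positive $\sigma_f$ measure has a subset of positive $\sigma_f$ measure on which (b) and (c) hold. For compact $E$, the values $y$ with $\cS^\alpha(E\cap f^{-1}(y))>1/n$ form a set of finite $\cH^t$ measure, because $\sigma_f(E)<\infty$. So the given set contains a compact set $E_0$ of positive measure such that $\sigma_f\approx\mu$ on $E_0$ and $Y=f(E_0)$ has finite $\cH^t$ measure.

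Upper densities are finite almost everywhere, both in $Y$ and in almost every level set. By Remark \ref{borel}, there is a compact set $E_1\subset E_0$ of positive measure such that, uniformly for $x\in E_1$ and small $r$,
\begin{equation}\label{upper}
\cH^t(Y\cap B(f(x),r))\lesssim r^t,\qquad\cS^\alpha\big(E_0\cap f^{-1}(f(x))\cap B(x,r)\big)\lesssim r^\alpha .
\end{equation}
Since $\mu\lesssim\sigma_f$ on $E_1$, for all $x\in\G$, all Borel $S\subset\ell^\infty$ and small $R$ we have
\begin{equation}\label{preimage}
\mu\big(E_1\cap B(x,R)\cap f^{-1}(S)\big)\lesssim R^\alpha\,\cH^t(Y\cap S).
\end{equation}
Choose a compact set $E_2\subset E_1$ of positive measure such that $\mu(E_1\cap B(x,r))\gtrsim r^Q$, uniformly for $x\in E_2$ and small $r$. Then \eqref{preimage}, with $R=r$ and $S=B(f(x),r)$, gives $\cH^t(Y\cap B(f(x),r))\gtrsim r^t$ for $x\in E_2$. Comparing with \eqref{upper}, we see that for small $r\le R$ an $r$-separated subset of $f(E_2\cap B(x,R))$ has $\lesssim(R/r)^t$ points.

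Let $x_0$ be a density point of $E_2$. The last bound passes to every blow-up at $x_0$ and gives (b). By \eqref{upper}, if $S$ is a ball of small radius $r$, the left-hand side of \eqref{preimage} is $\lesssim R^\alpha r^t$. This also passes to the limit and gives (c).
\end{proof}

We can now prove the dimension gap. No assumption on the target is needed.

\begin{theo}\label{gap}
Let $0<t\le Q$ and let $f:A\to X$ be a Lipschitz map into a metric space. At $\sigma_f$-a.e. point of $A$, the rank $k$ of $\md f$ satisfies
$$k=t\qquad\text{or}\qquad h(\G)-1\le k<t-1 .$$
\end{theo}

\begin{proof}
Let $x_0$, $N$ and $\rho$ be as in Proposition \ref{blowup}, and let $k=\rank N$. Put $\K=\ker L_N$ and $D(x,R)=x\K\cap B(x,R)$. This set is star-shaped with respect to the dilations centered at $x$, so it is connected. Let $Y$ be the metric space associated with $(\G,\rho)$ and let $F:\G\to Y$ be the projection. By (a), $L_N=g\circ F$ with $g$ Lipschitz. Fubini's theorem shows that the $r$-neighbourhood of a Borel subset $S$ of a coset of $\K$ has $\mu$-measure $\gtrsim r^k\cS^{Q-k}(S)$.

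\medskip
\textbf{Claim 1.} We have $k\le t$. If $k<t$, then $\diam F(D(x,R))\gtrsim R$ for all $x$ and $R$.

The set $g(F(B(o,1)))$ contains a $k$-dimensional ball, so (b) gives $k\le t$. Suppose that $\diam F(D(x,R))\le r\le R$. The $r$-neighbourhood of $D(x,R)$ is contained in $\{y\in B(x,2R):\rho(x,y)\le2r\}$. By (c), $r^kR^{Q-k}\lesssim r^tR^{Q-t}$. If $k<t$, this means $r\gtrsim R$.

\medskip
From now on we assume $k<t$.

\medskip
\textbf{Claim 2.} We have $k\ge h(\G)-1$.

The function $|z|_\rho=\sup_x\rho(x,xz)$ is symmetric, subadditive and continuous. Its zero set is a closed subgroup, whose Lie algebra $\mathfrak h$ contains $\ker N$ by (a). We show that $\mathfrak h$ is an ideal.

Divide by the largest ideal contained in $\mathfrak h$. The function $|\cdot|_\rho$ descends to the quotient, and we must prove that the image $\mathfrak h'$ of $\mathfrak h$ is zero. Otherwise take a nonzero $U\in\mathfrak h'$ in the last term of the lower central series that meets $\mathfrak h'$ nontrivially. Since $\mathfrak h'$ contains no nonzero ideal, $U$ is not central. So there are $V$ and $m\ge1$ such that $U'=\mathrm{ad}_U^mV/m!$ is nonzero and $[U,U']=0$. For every real $a$,
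$$\exp(\tau U)\exp(a\tau^{-m}V)\exp(-\tau U)\longrightarrow\exp(aU')\qquad\text{as }\tau\to\infty,$$
and $|\cdot|_\rho$ tends to zero along this curve. Hence $U'\in\mathfrak h'$, against the choice of $U$.

If $[\ker N,V_1]=V_2$, the ideal $\mathfrak h$ contains the Lie algebra of $\K$, which contradicts Claim 1. So some nonzero form $\omega$ on $V_2$ vanishes on $[\ker N,V_1]$. Then $\omega([\cdot,\cdot])$ has rank at most $k$, and the claim follows.

\medskip
\textbf{Claim 3.} We have $k<t-1$.

Suppose that $t\le k+1$. By (b) and Theorem \ref{eil} applied to $g$, the set $F(x\K\cap B(o,2))$ has finite $\cH^1$ measure for almost every coset, and zero measure if $t<k+1$. Let $v_n$ be the distance functions from the points of a dense sequence in $Y$. The functions $v_n\circ F$ are Lipschitz and constant in the directions of $\ker N$. So at a.e. point their Pansu differentials all exist and vanish on $\K$. Fix $x_1\in B(o,1)$ such that this happens at $\cS^{Q-k}$-a.e. point of $x_1\K$, and such that the above bound on $\cH^1$ holds for this coset. The set $\Sigma=F(D(x_1,1))$ is a continuum of finite length. It is not a point, by Claim 1. Therefore $t=k+1$.

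For $z\in D(x_1,1)$ and $r\le1$, apply (c) to the $r$-neighbourhood of $\{y\in D(x_1,1):\rho(z,y)\le r\}$. It shows that this set has $\cS^{Q-k}$ measure $\lesssim r$. Hence every $\cH^1$-null subset of $\Sigma$ has null preimage in $D(x_1,1)$.

A continuum of finite length is covered, up to a null set, by countably many Lipschitz curves $\gamma$, and the metric speed of $\gamma$ is a.e. equal to $\sup_n|(v_n\circ\gamma)'|$; see \cite[Chapter 4]{AT}. Thus almost all of $\Sigma$ is a countable union of compact sets $\Sigma'$, on each of which some $v_n$ is bi-Lipschitz. We can therefore choose $\Sigma'$, the corresponding $v_n$, and a point $x$ in the relative interior of $D(x_1,1)$ such that the differential of $v_n\circ F$ at $x$ vanishes on $\K$ and
$$\cH^1\big((\Sigma\setminus\Sigma')\cap B(F(x),R)\big)=o(R).$$
For small $R$, the continuum $F(D(x,R))$ lies in $\Sigma\cap B(F(x),R)$ and has length $\gtrsim R$ by Claim 1. Its intersection with $\Sigma'$ then has length $\gtrsim R$. So the oscillation of $v_n\circ F$ on $D(x,R)$ is $\gtrsim R$. By the choice of $x$ this oscillation is $o(R)$, a contradiction.
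\end{proof}

\section{Regular fibrations}

Set $\kappa(\G)=1$ if $\dim[\mathfrak g,\mathfrak g]=1$, and $\kappa(\G)=s$ otherwise. The existence part of Theorem \ref{main2} will follow from the next result, applied to quotients of $\G$.

\begin{theo}\label{construction}
If $0<\alpha<\kappa(\G)$, then $\G$ admits a $(Q-\alpha)$-regular fibration.
\end{theo}

At each scale $r_j$ we identify a point with finitely many of its translates under a lattice of the commutator subgroup (Claim 1). The identifications change across certain boundaries. We place these in general position, so that a small ball meets boundedly many of those from larger scales (Claims 2 and 4). The translations are short enough not to collapse the distance (Claim 3). Finally we switch them on or off, so that the first $j$ scales identify every point with about $r_j^{-\alpha}$ others (Claim 5).

\begin{proof}
We may take for $d$ a Carnot--Carath\'eodory distance, which is geodesic. Suppose that $\dim[\mathfrak g,\mathfrak g]\ge2$. Choose independent vectors $Z\in V_s$ and $W$, with $W\in V_s$ if $\dim V_s\ge2$ and $W\in V_{s-1}$ otherwise. In both cases $W$ has degree at least $2$. The elements $(w,z)=\exp(wW+zZ)$ form an abelian normal subgroup $\A$, and
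\begin{equation}\label{shear}
x^{-1}(w,z)\,x=(w,z+\lambda(x)w),
\end{equation}
where $\lambda:\G\to\R$ is an h-homomorphism, equal to zero if $s=2$. If $\dim[\mathfrak g,\mathfrak g]=1$, we take $\A=\exp V_2$, and the coordinate $w$ is to be ignored everywhere below.

Let $\Lambda\subset\A$ be the lattice of integer points. After multiplying $W$ and $Z$ by a large constant, \eqref{shear} gives
\begin{equation}\label{sep}
d(x,gx)\ge100\qquad\text{for all }x\in\G,\ g\in\Lambda\setminus\{o\}.
\end{equation}
The group $\A$ always acts by left translations. These are isometries, so $d(x,gg'x)\le d(x,gx)+d(x,g'x)$.

Let $P$ be maximal among the $\Lambda$-invariant $1$-separated subsets of $\G$. By \eqref{sep}, every point of $\G$ is within distance $1$ of $P$. Colour $P$ with finitely many colours $1,\dots,K$, one orbit at a time, so that the colour is $\Lambda$-invariant and distinct points of the same colour are at distance greater than $30$.

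We use two large integers $\beta$ and $\ell$, with $\ell$ a multiple of $\beta$, and we put $b=\beta^{\kappa(\G)}$. Up to the end of Claim 3, implicit constants do not depend on $\beta$ and $\ell$.

\medskip
\textbf{Claim 1.} If $\beta$ is large, there is a $\delta_\ell\Lambda$-invariant partition of $P$ into \emph{blocks}, each contained in a $\Lambda$-orbit, with the following properties. Let $\Gamma(p)$ be the set of $g\in\Lambda$ such that $gp$ lies in the block of $p$.
\begin{itemize}
\item[(i)] $\#\Gamma(p)=b$. If $g\in\Gamma(p)$, then $p^{-1}gp=(w,z)$ with $|w|\le\beta$ and $|z|\le\beta^{s-1}$.
\item[(ii)] For every $x\in\G$, the sets $\Gamma(p)$ with $p\in P\cap B(x,6)$ have at least $b/(20K)^2$ common elements.
\end{itemize}

Attach to each orbit $\Lambda p$ its own copy of the plane $p\A$, with coordinates $p\cdot(w,z)$. The orbit meets each line $w\in\Z$ in a translate of $\Z$. Call two distinct orbits \emph{neighbours} if they contain points $p,p'$ with $d(p,p')\le12$. An orbit has at most $K$ neighbours. We compare the planes of two neighbours through the map $gp\mapsto gp'$, $g\in\A$. By \eqref{sep} this map depends only on the two orbits, and it sends one orbit onto the other. By \eqref{shear} it has the form
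$$(w,z)\mapsto(w+w_0,\,z+z_0+\eta w),\qquad|\eta|\lesssim1,$$
with $\eta=0$ if $s=2$.

Cut each plane into half-open strips along lines $w\in w_*+\beta\Z$. Choosing $w_*$ one orbit at a time, we make the lines of neighbours at least $\beta/(10K)$ apart. Next cut each strip into half-open rectangles along segments $z\in z_*+\beta^{s-1}\Z$. We require that, on each line where $w$ is constant, the cuts of neighbours be at least $\beta^{s-1}/(10K)$ apart. A strip meets at most $2K$ strips of neighbours. Each of these excludes, for $z_*$ modulo $\beta^{s-1}$, an interval of length at most $\beta^{s-1}/(5K)+|\eta|\beta$. So for large $\beta$ a choice is always available.

Since $\beta$ divides $\ell$, the group $\delta_\ell\Lambda$ permutes the strips of each plane, and the stabilizer of a strip translates $z$ by multiples of $\beta^{s-1}$. Its action commutes with the comparison maps. We can therefore cut all the strips in a $\delta_\ell\Lambda$-orbit at once and equivariantly. The blocks are the traces of the rectangles on the orbits, and (i) is clear.

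The points of $P\cap B(x,6)$ belong to mutually neighbouring orbits and correspond to one another. The common elements in (ii) correspond to the orbit points in the intersection of their rectangles. The intersection of their strips has width at least $\beta/(10K)$. Over it the cuts of different orbits do not cross. So the intersection of the rectangles, which is not empty, meets each line of this strip in an interval of length at least $\beta^{s-1}/(10K)$. This proves (ii).

\medskip
Put $r_j=\ell^{-j}$, $\Lambda_j=\delta_{r_j}\Lambda$ and $P_j=\delta_{r_j}P$, so that $\Lambda_{j-1}\subset\Lambda_j$. For $j\ge1$, dilation defines the colours, the \emph{blocks of level $j$}, and the sets $\Gamma(p)\subset\Lambda_j$ for $p\in P_j$; a point of $P_j$ is always understood to carry its level. The blocks of level $j$ are permuted freely by $\Lambda_{j-1}$. Mark a point $x_T$ in each of them, equivariantly under $\Lambda_{j-1}$.

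We now fix the parameters. Choose algebraically independent numbers $a(c,m)\in[1,2]$, for $1\le c\le K$ and $0\le m\le2K$. There are finitely many square matrices whose entries are, up to sign, distinct numbers from this list, and they are all invertible. So there is $\theta\in(0,1/4)$ such that each of these matrices $M$ satisfies
\begin{equation}\label{matrix}
|M\xi|_\infty>2K\theta\qquad\text{whenever }|\xi|_\infty\ge1 .
\end{equation}
Let $\eps=\theta/4$. A block $T$ of level $j$ has diameter $\lesssim\beta r_j=(\beta/\ell)r_{j-1}$. We fix the ratio $\ell/\beta$ large enough for the proof of Claim 3 and for
\begin{equation}\label{small}
\diam T+12r_j\le\eps r_{j-1}.
\end{equation}
In particular
\begin{equation}\label{short}
d(y,gy)\le\eps r_{j-1}\qquad\text{if }p\in P_j,\ y\in B(p,6r_j),\ g\in\Gamma(p).
\end{equation}
Then we fix $\beta$ so large that Claim 1 holds and $b/(20K)^2\ge\ell^\alpha$. This is possible because $\alpha<\kappa(\G)$.

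We say that a set \emph{cuts} a ball if the ball meets both the set and its complement. An \emph{index} is a pair $\iota=(i,c)$ formed by a level $i\ge1$ and a colour $c$. Indices are ordered lexicographically.

\medskip
\textbf{Claim 2.} There are Borel sets $O_\iota$ with the following properties.
\begin{itemize}
\item[(i)] The set $O_{(i,c)}$ is $\Lambda_i$-invariant. It is the union, over the points $p\in P_i$ of colour $c$, of sets $U_p$ with $B(p,4r_i)\subset U_p\subset B(p,6r_i)$.
\item[(ii)] A ball of radius $2\eps r_j$ is cut by at most $2K$ of the sets $O_\iota$ of level at most $j$.
\item[(iii)] Suppose that $g\in\Gamma(p)$ for all $p\in P_j\cap B(x,4r_j)$. Then, for every $\iota$ and every $y\in B(x,r_j)$, we have $y\in O_\iota$ if and only if $gy\in O_\iota$.
\end{itemize}

We define by induction on $k$ approximations $O_\iota^k$, for the indices of level at most $k$, such that
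\begin{equation}\label{general}
\text{every ball of radius $\theta r_k$ is cut by at most $2K$ of the sets }O^k_\iota .
\end{equation}
For $\iota=(k,c)$, let $O_\iota^k$ be the union of the balls $B(p,5r_k)$ with $p\in P_k$ of colour $c$. This settles the case $k=1$.

Let $\iota$ have level less than $k$, and let $T$ be a block of level $k$ and colour $c$. Let $m$ be the number of indices $\iota'\ge\iota$ of level less than $k$ such that $O^{k-1}_{\iota'}$ cuts $B(x_T,\theta r_{k-1})$. By induction $m\le2K$. For $p\in T$, put $a_\iota(p)=a(c,m)$ if $x_T\in O_\iota^{k-1}$, and $a_\iota(p)=-a(c,m)$ otherwise. Define
$$\psi_p(x)=\max\Big\{0,\,2-\frac{d(x,p)}{r_k}\Big\},\qquad\phi_\iota^k=\sum_{p\in P_k}a_\iota(p)\psi_p,\qquad O_\iota^k=\{\phi_\iota^k>0\}.$$

To check \eqref{general}, suppose that $O_\iota^k$ cuts $B(x,\theta r_k)$ and that $\iota$ has level less than $k$. Then $|\phi_\iota^k(x)|\le2K\theta$, and $a_\iota$ takes both signs on $P_k\cap B(x,3r_k)$. By \eqref{small}, $O_\iota^{k-1}$ cuts $B(x_T,\theta r_{k-1})$ for every block $T$ of level $k$ that meets $B(x,3r_k)$. So, for each such block, different indices $\iota$ of this kind have different values of $m$.

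The points $p$ with $\psi_p(x)>0$ have distinct colours; let $n\le K$ be their number. Moreover $\max_p\psi_p(x)\ge1$. If there were $n$ indices of the above kind, the $n\times n$ matrix $(a_\iota(p))$ and the vector $(\psi_p(x))$ would contradict \eqref{matrix}. Hence there are fewer than $K$ of them. Adding the $K$ indices of level $k$ gives \eqref{general}.

Let $O_\iota$ be the set of points that lie in $O_\iota^k$ for infinitely many $k$. The definition of $O_\iota^k$ involves only indices $\iota'\ge\iota$, whose level is at least that of $\iota$. By induction $O^k_{(i,c)}$ is therefore $\Lambda_i$-invariant, and so is $O_{(i,c)}$. If $B(x,2\eps r_k)\subset O_\iota^k$, then \eqref{small} gives $B(x,2\eps r_{k+1})\subset O_\iota^{k+1}$, and so $x\in O_\iota$. The same holds for the complements. Taking $k=i$ proves (i), with $U_p=O_{(i,c)}\cap B(p,6r_i)$. Taking $k=j$ shows that, if $O_\iota$ cuts $B(x,2\eps r_j)$, then $O^j_\iota$ cuts $B(x,\theta r_j)$. This proves (ii).

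For (iii), set $R_j=2r_j$ and $R_k=R_{k-1}-2\theta r_{k-1}$ for $k>j$, so that $R_k\ge r_j$. We show by induction on $k\ge j$ that $g$ preserves membership in all the sets $O_\iota^k$ on $B(x,R_k)$. For indices of level $k$ this follows from invariance, so consider the others. If $k=j$, then $a_\iota(gp)=a_\iota(p)$ for $p\in P_j\cap B(x,4r_j)$, so $\phi^j_\iota(gy)=\phi^j_\iota(y)$ on $B(x,R_j)$. Let $k>j$ and $y\in B(x,R_k)$, and let $T$ be a block of level $k$ containing a point $p$ with $\psi_p(y)>0$. Then $B(x_T,\theta r_{k-1})\subset B(x,R_{k-1})$. Also $x_{gT}=gx_T$, because $g\in\Lambda_{k-1}$. The inductive hypothesis gives $a_\iota(gp)=a_\iota(p)$, hence $\phi^k_\iota(gy)=\phi^k_\iota(y)$. The claim is proved.

\medskip
For $j\ge1$ and $y\in\G$ define
$$\Gamma_j(y)=\bigcap\{\Gamma(p):p\in P_j,\ y\in U_p\}.$$
By Claim 1, $\ell^\alpha\le\#\Gamma_j(y)\le b$. We will use twice the following observation. Let $p\in P_i$, $g\in\Gamma(p)$ and $g'\in\Lambda_{i-1}$. Then
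\begin{equation}\label{stay}
\gamma g\in\Gamma(p)\qquad\text{whenever }y\in B(g'gp,4r_i)\text{ and }\gamma\in\Gamma_i(y),
\end{equation}
because $\gamma\in\Gamma(g'gp)=\Gamma(gp)=g^{-1}\Gamma(p)$.

A \emph{chain} is a finite sequence of steps of two kinds. A \emph{move} $y\mapsto yv$, with $v\in\G$, costs $\|v\|$. A \emph{jump of level $i$} is a step $y\mapsto\gamma y$ with $\gamma\in\Gamma_i(y)$, and it costs nothing. Let $g_i$ be the product of the jumps of level $i$ in a chain starting at $x$. Since $\A$ is abelian, the chain ends at $(g_1g_2\cdots)\,xv$, where $\|v\|$ is at most its cost.

\medskip
\textbf{Claim 3.} Let $j\ge0$. For a chain starting at $x$ with cost at most $\eps r_j$, we have $d(x,g_{j+1}g_{j+2}\cdots x)\le\eps r_j$. In particular the chain ends in $g_1\cdots g_jB(x,2\eps r_j)$.

Fix $n$ and consider chains whose jumps have level at most $n$. The claim is trivial for $j\ge n$, and we argue by downward induction on $j$. Write $g=g_{j+1}g_{j+2}\cdots$.

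Take first a chain of cost at most $\eps r_{j+1}$, and let $p\in P_{j+1}\cap B(x,r_{j+1})$. The inductive hypothesis applies to all its initial parts. Together with \eqref{stay}, it shows that $g_{j+1}\in\Gamma(p)$ after every step. By Claim 1(i), \eqref{shear} and the inductive hypothesis, $\delta_{1/r_{j+1}}(x^{-1}gx)=(w,z)$ with $|w|\lesssim\beta$ and $|z|\lesssim\beta^{s-1}$. Recall that $W$ has degree at least $2$, $Z$ has degree $s$, and $\beta\le\ell$. So both coordinates of $\delta_{1/r_j}(x^{-1}gx)$ are $\lesssim\beta/\ell^2$ in absolute value.

Since $d$ is geodesic, a chain of cost at most $\eps r_j$ can be subdivided into $\ell$ chains of cost at most $\eps r_{j+1}$. Each of them starts at a point of $\A\,B(x,r_j)$. By \eqref{shear}, conjugating by $x$ instead of by that point changes the last bound only by a constant factor. Adding the $\ell$ contributions, we find that for the whole chain the coordinates of $\delta_{1/r_j}(x^{-1}gx)$ are $\lesssim\beta/\ell$. The constant is independent of $j$ and $n$. So $\|x^{-1}gx\|\le\eps r_j$ if $\ell/\beta$ is large, and the claim follows.

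\medskip
We now declare each block \emph{active} or \emph{inactive}, one level at a time. Once level $j$ has been treated, we put $\Gamma_j^*(y)=\Gamma_j(y)$ if all $p\in P_j$ with $y\in U_p$ lie in active blocks, and $\Gamma_j^*(y)=\{o\}$ otherwise. We also put
$$m_0=1,\qquad m_j(y)=\prod_{i=1}^j\#\Gamma_i^*(y).$$
Suppose that the levels less than $j$ have been treated. For a block $T$ of level $j$ let $U_T=\bigcup_{p\in T}U_p$. Link $T$ to $\gamma T$ whenever $\gamma\in\Gamma_i^*(y)$ for some $i<j$ and $y\in U_T$, and consider the equivalence relation generated by the links. The blocks of a class are declared active if and only if $m_{j-1}(y)<r_j^{-\alpha}$ for some $T$ in the class and some $y\in U_T$.

For $\gamma\in\Gamma_l^*(y)$ we have
\begin{equation}\label{commute}
\Gamma_l^*(\gamma y)=\gamma^{-1}\Gamma_l^*(y),\qquad\Gamma_i^*(\gamma y)=\Gamma_i^*(y)\quad\text{for }i\ne l .
\end{equation}
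Indeed, if $i<l$, then $y$ and $\gamma y$ lie in the same sets $U_p$ with $p\in P_i$, by Claim 2(iii) and \eqref{short}. If $i\ge l$, the sets of level $i$ containing $\gamma y$ are the $U_{\gamma p}$ with $y\in U_p$. For $i=l$, the points $p$ and $\gamma p$ lie in the same block. For $i>l$, their blocks are linked and $\Gamma(\gamma p)=\Gamma(p)$. In particular, linking is a symmetric relation.

Fix $x$ and $j$, and let $B=B(x,2\eps r_j)$. Call a tuple $(g_1,\dots,g_j)$ \emph{reachable from $B$} if it is obtained from $(o,\dots,o)$ by finitely many operations of the following type: replace one entry $g_i$ by $\gamma g_i$, where $\gamma\in\Gamma_i^*(y)$ and $y\in g_1\cdots g_jB$. Choose points $p_i\in P_i\cap B(x,r_i)$.

\medskip
\textbf{Claim 4.} There is a set $I$ of at most $2K$ levels such that every tuple reachable from $B$ satisfies:
\begin{itemize}
\item[(i)] $g_i\in\Gamma(p_i)$, and so $d(x,g_ix)\le\eps r_{i-1}$, for all $i\le j$;
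\item[(ii)] if $i\le j$ and $i\notin I$, then $g_i\in\Gamma_i^*(x)$ and $\#\Gamma_i^*=\#\Gamma_i^*(x)$ on $g_1\cdots g_jB$.
\end{itemize}

We use induction on the number of operations. If (i) holds and $y\in g_1\cdots g_jB$, then
$$d(y,g_1\cdots g_ip_i)\le2\eps r_j+\sum_{l>i}\eps r_{l-1}+r_i\le4r_i .$$
By \eqref{stay}, (i) holds after the next operation too.

Let $I$ be the set of levels $i\le j$ such that some $O_{(i,c)}$ cuts $B$. By Claim 2(ii), $\#I\le2K$. By Claim 2(iii), an operation does not change the family of sets $O_\iota$ that cut $g_1\cdots g_jB$. So for $i\notin I$ the set $\Gamma_i^*$ is constant on this ball. By \eqref{commute} its value is $g_i^{-1}\Gamma_i^*(x)$. This value contains $o$, and (ii) follows.

\medskip
\textbf{Claim 5.} We have $r_j^{-\alpha}\le m_j\le b^{4K+1}r_j^{-\alpha}$ everywhere, for all $j\ge0$.

This is true for $j=0$; assume it for $j-1$. If $m_{j-1}(y)\ge r_j^{-\alpha}$, the lower bound at $y$ is clear. Otherwise all blocks $T$ of level $j$ with $y\in U_T$ are active, and $m_j(y)\ge\ell^\alpha m_{j-1}(y)\ge r_j^{-\alpha}$.

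The upper bound is clear if $\Gamma_j^*(y)=\{o\}$. Otherwise $y\in U_T$ for an active block $T$. By \eqref{small}, $U_T$ lies in $B=B(x_T,2\eps r_{j-1})$. Every block equivalent to $T$ therefore has the form $g_1\cdots g_{j-1}T$, for a tuple reachable from $B$. By Claim 4, any two values of $m_{j-1}$ on the corresponding balls $g_1\cdots g_{j-1}B$ have ratio at most $b^{4K}$. One of these values is less than $r_j^{-\alpha}$. Hence $m_j(y)\le b\,m_{j-1}(y)\le b^{4K+1}r_j^{-\alpha}$.

\medskip
Let $\rho(x,y)$ be the infimum of the costs of the chains from $x$ to $y$ whose jumps are taken from the sets $\Gamma_i^*$. By \eqref{commute} such chains can be reversed, so $\rho$ is a pseudodistance, and $\rho\le d$. Let $X$ be the associated metric space and let $f:\G\to X$ be the projection.

\medskip
\textbf{Claim 6.} The map $f$ is a $t$-regular fibration, with $t=Q-\alpha$.

Let $0\le l\le j$ and $\rho(x,y)<\eps r_j$. Claim 3, applied to the initial parts of a chain from $x$ to $y$, gives $y\in g_1\cdots g_jB$ for a tuple reachable from $B=B(x,2\eps r_j)$. If $g_i$ is the first entry different from $o$, then $d(x,y)\ge98r_i$, by \eqref{sep} and Claim 4(i). So $y\in B(x,r_l)$ forces $g_1=\dots=g_l=o$. By Claim 4, at most $b^{2K}m_j(x)/m_l(x)$ tuples remain. By Claim 5,
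\begin{equation}\label{cover}
\begin{gathered}
\{y\in B(x,r_l):\rho(x,y)<\eps r_j\}\\
\text{is covered by $\lesssim(r_l/r_j)^\alpha$ balls of radius $r_j$.}
\end{gathered}
\end{equation}
Letting $j\to\infty$ gives the upper bound in \eqref{R2}.

Conversely, choose any $\gamma_i\in\Gamma_i^*(x)$ for $i>l$. By \eqref{commute} the points $\gamma_{l+1}\cdots\gamma_jx$ lie in $f^{-1}(f(x))$. By \eqref{short} they converge to a point of $f^{-1}(f(x))\cap B(x,r_l)$. Two sequences that first differ at level $i$ give points at distance at least $99r_i$, and this holds for the finite products as well. Push forward the product of the uniform probability measures on the sets $\Gamma_i^*(x)$. The resulting measure gives a ball of radius $r_j$ a mass at most $m_l(x)/m_j(x)\approx(r_j/r_l)^\alpha$. This proves the lower bound in \eqref{R2}.

Let $\nu$ be the image of $\mu$ under $f$. By Claim 3, $\rho(x,y)<\eps$ implies $y\in B(x,1)$. So \eqref{cover} with $l=0$ gives $\nu(B(f(x),r))\lesssim r^t$ for small $r$. On the other hand, $f^{-1}(B(f(x),r_j))$ contains all points $\gamma_1\cdots\gamma_jy$ with $y\in B(x,r_j)$ and $\gamma_i\in\Gamma_i^*(y)$. The translates of $B(x,r_j)$ under $\Lambda_j$ are disjoint, so
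$$\nu(B(f(x),r_j))\ge\int_{B(x,r_j)}m_j\,d\mu\gtrsim r_j^t .$$
Therefore $\cH^t\approx\nu$ on $X$, and the second bound in \eqref{R1} follows.

Finally, for $l\ge1$, \eqref{cover} gives $\mu(B(x,r_l)\cap f^{-1}(S))\lesssim r_l^\alpha(\diam S)^t$ for all Borel sets $S\subset X$ of small diameter. Summing over a covering of $f(B(x,r_l))$, we get $r_l^Q\lesssim r_l^\alpha\,\cH^t(f(B(x,r_l)))$. This is the first bound in \eqref{R1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
A $t$-regular fibration has nonzero coarea measure. By Theorem \ref{gap}, either $t$ is the rank of a seminorm on $V_1$, or $t>h(\G)$. Conversely, for an integer $t\le\dim V_1$, any h-homomorphism onto $\R^t$ is a $t$-regular fibration.

Let $h(\G)<t\le Q$, and let $\omega$ be a form that gives the least rank $2n$ in Definition \ref{def:h}. We build a sequence of quotients $\G=\G_0\to\G_1\to\dots\to\H^n$, of metric dimensions $Q_i$. As long as the commutator algebra has dimension at least $2$, we divide by a line of the last layer, chosen in $\ker\omega$ if the step is $2$. We arrive at a group $\H^n\times\R^m$, and then we remove the factors $\R$ one at a time. At each stage $Q_{i+1}=Q_i-\kappa(\G_i)$. Hence the intervals $(Q_i-\kappa(\G_i),Q_i]$ cover $(2n+1,Q]$.

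Choose $i$ so that $t$ lies in the corresponding interval. Then $t$ exceeds the dimension of the first layer of $\G_i$. The group $\G_i$ has a $t$-regular fibration $f'$, given by Theorem \ref{construction} if $t<Q_i$ and by the identity if $t=Q_i$. Let $\pi:\G\to\G_i$ be the projection and put $f=f'\circ\pi$. Then $\rank\md f<t$.

We endow $\G_i$ with the quotient distance, so that $\pi$ maps balls onto balls of the same radius. Then $f$ satisfies \eqref{R1}. Let $S$ be a level set of $f'$. The measure
$$E\mapsto\int_S\cS^{Q-Q_i}(E\cap\pi^{-1}(y))\,d\cS^{Q_i-t}(y)$$
gives mass $\approx r^{Q-t}$ to small balls of radius $r$ centered on $\pi^{-1}(S)$. It is therefore comparable to $\cS^{Q-t}$ on $\pi^{-1}(S)$, and \eqref{R2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $A_t$ be the part of $A$ where $\md f$ has rank $t$. By Proposition \ref{fullrank}, the left-hand side of \eqref{coarea} equals $\sigma_f(A_t)$, which is at most $\sigma_f(A)$. If $t\le h(\G)$, the second alternative in Theorem \ref{gap} cannot occur, so $\sigma_f(A\setminus A_t)=0$ and equality holds. If $t>h(\G)$, the fibration of Theorem \ref{main2} makes the left-hand side zero and the right-hand side positive.
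\end{proof}

\section{Applications}

\begin{coro}\label{sard}
Let $0<t\le h(\G)$ and let $f:A\to X$ be a Lipschitz map into an arbitrary metric space. For $\cH^t$-a.e. $y\in X$, the rank of $\md f$ equals $t$ at $\cS^{Q-t}$-a.e. point of $f^{-1}(y)$. If $X$ has $\sigma$-finite $\cH^t$ measure, then for every measurable $\varphi:A\to[0,\infty]$
$$\int_A\varphi\,C_t(\md f)\,d\cS^Q=\int_X\int_{f^{-1}(y)}\varphi\,d\cS^{Q-t}\,d\cH^t(y).$$
\end{coro}

\begin{proof}
The first assertion follows from Theorem \ref{gap}. The second follows from Theorem \ref{main1} by approximation with simple functions.
\end{proof}

In particular, if $t<h(\G)$ is not an integer, then $\cH^t$-almost every level set is $\cS^{Q-t}$-null. The restriction on $t$ disappears for targets that admit a differentiation theorem.

\begin{coro}\label{rnp}
Let $0<t\le Q$, and let $X$ be a subset of $\sigma$-finite $\cH^t$ measure of a Banach space with the Radon--Nikod\'ym property. Then \eqref{coarea} holds for every measurable $A\subset\G$ and every Lipschitz map $f:A\to X$.
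\end{coro}

\begin{proof}
Since $A$ is doubling, $f$ extends to a Lipschitz map from $\G$ to the Banach space \cite{LN}. At almost every point the extension has a differential, which is a linear function of the first layer \cite{CK}. So at a.e. density point of $A$, every blow-up of $f$ vanishes on the cosets of the commutator subgroup. By Proposition \ref{blowup}(a), it vanishes on the cosets of $\K=\ker L_N$. Claim 1 in the proof of Theorem \ref{gap} now shows that the rank equals $t$ at $\sigma_f$-a.e. point of $A$. We conclude by Proposition \ref{fullrank}.
\end{proof}

\begin{rema}
Let $f:\G\to X$ be one of the fibrations constructed for $t>h(\G)$. No Borel subset of $X$ of positive $\cH^t$ measure has a bi-Lipschitz embedding into a Banach space with the Radon--Nikod\'ym property. Indeed, the composition of $f$ with such an embedding would contradict Corollary \ref{rnp}.
\end{rema}

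\begin{rema}
For $\H^n$, the dimensions of regular fibrations form the set $\{1,\dots,2n\}\cup(2n+1,2n+2]$. For the Engel group the set is $\{1,2\}\cup(3,7]$. For the quaternionic Heisenberg group of topological dimension $7$ it is $\{1,2,3,4\}\cup(5,10]$. By Theorem \ref{gap}, outside these sets the coarea measure of every Lipschitz map into every metric space vanishes. So a nonzero coarea integral can occur in dimension $t$ exactly when it can occur with uniformly Ahlfors regular level sets.
\end{rema}

\end{document}
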